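\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{war}[thm]{Warning}
\numberwithin{equation}{section}

\newcommand{\Ca}{\mathcal C}\newcommand{\Da}{\mathcal D}
\newcommand{\Ma}{\mathcal M}\newcommand{\Na}{\mathcal N}
\newcommand{\Ta}{\mathcal T}\newcommand{\Za}{\mathcal Z}
\newcommand{\mf}{\mathfrak m}\newcommand{\gf}{\mathfrak g}
\newcommand{\kf}{\mathfrak k}\newcommand{\hf}{\mathfrak h}
\newcommand{\eps}{\varepsilon}\newcommand{\tk}{\tilde k}
\newcommand{\Ger}{\mathsf{Ger}}
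\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\PV}{PV}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\thick}{thick}\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Smooth and proper $E_2$-algebras and isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the fully dualizable objects in the higher Morita category of
$E_2$-algebras in $2$-periodic complexes over $\mathbb C$. The indecomposable
ones are in bijection with isolated hypersurface singularities, up to stable
right equivalence. It is enough to assume that the underlying associative
algebra is smooth and proper.

As an application we characterize Landau--Ginzburg models intrinsically: a
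nonzero smooth and proper $2$-periodic dg category is the category of matrix
factorizations of an isolated singularity if and only if its bimodules are
generated by the diagonal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Locally constant factorization algebras on $\mathbb R^n$ are $E_n$-algebras
\cite{HA}, and constructible ones describe defects between them. Karlsson,
Scheimbauer and Walde \cite{KSW} showed how to glue constructible factorization
algebras and how to describe them near a cone point. One purpose of their work
is the construction of higher Morita categories. These serve as targets for
extended topological field theories, and by the cobordism hypothesis \cite{Lur}
the framed theories correspond to the fully dualizable objects.

Scheimbauer--Steffens--Stewart \cite{SSS} and Bustillo Vazquez \cite{BV} have
since proved Lurie's criterion for full dualizability. For $n=2$ it says that an
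$E_2$-algebra $A$ is fully dualizable if and only if it is a perfect module over
each of
\begin{equation}\label{eq:criterion}
  \text{the ground ring},\qquad A\otimes A^{\op},\qquad
  U_A:=\int_{\mathbb R^2\setminus\{0\}}A .
\end{equation}
The first two conditions say that the associative algebra underlying $A$ is
\emph{proper} and \emph{smooth}. The criterion leaves open which algebras
satisfy it. The goal of this article is to answer that question in $2$-periodic
complexes over $k=\mathbb C$, the setting of Landau--Ginzburg models and of most
Fukaya categories.

Let $f\in k[[x_1,\dots,x_r]]$ have an isolated critical point at the origin,
with $f(0)=0$. We allow $r=0$. Polyvector fields with the Schouten bracket form
a dg Gerstenhaber algebra
\[
  \PV(f):=\bigl(k[[x_1,\dots,x_r]][\xi_1,\dots,\xi_r],\ d=\{f,-\}\bigr),
\]
whose cohomology is the Jacobian ring
$\Jac(f)=k[[x]]/(\partial_1f,\dots,\partial_rf)$. Formality of the little disks
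operad turns $\PV(f)$ into an $E_2$-algebra $A_f$. Our main theorem says that
these algebras account for all examples.

\begin{thmx}[Theorem~\ref{thm:main}]\label{thmx:A}
For a $2$-periodic $E_2$-algebra $A$ over $\mathbb C$ the following are
equivalent.
\begin{enumerate}
\item The underlying associative algebra of $A$ is smooth and proper.
\item $A$ is fully dualizable in the higher Morita category.
\item $A\simeq A_{f_1}\times\dots\times A_{f_s}$, where each $f_i$ vanishes to
order at least $3$ and has an isolated critical point.
\end{enumerate}
The $f_i$ are unique up to order and changes of coordinates. The algebra $A$ is
invertible if and only if $s=1$.
\end{thmx}

In particular the third condition in \eqref{eq:criterion} is redundant here.
The theorem also lists all $2$-periodic $E_2$-analogues of Azumaya algebras, in
the sense of Haugseng \cite[Section~1.2]{Hau}.

The main application concerns categories. We write $\MF(f)$ for the
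$2$-periodic dg category of matrix factorizations of $f$.

\begin{thmx}[Theorem~\ref{thm:recognition}]\label{thmx:B}
A nonzero smooth and proper $2$-periodic dg category over $\mathbb C$ is Morita
equivalent to $\MF(f)$, for some $f$ with an isolated critical point, if and only
if the diagonal bimodule generates all bimodules.
\end{thmx}

In terms of field theory, Landau--Ginzburg models with one isolated critical
point are exactly the two-dimensional theories in which every line defect can be
built from the invisible one. Without that assumption we still get a splitting.

\begin{thmx}[Corollary~\ref{cor:splitting}]\label{thmx:C}
Let $\Ma$ be a presentable $2$-periodic dg category whose algebra of Hochschild
cochains is smooth and proper. Then $\Ma$ is a finite product of categories of
the form $\operatorname{Ind}\MF(f_i)\otimes\Da_i$, where the $f_i$ are the
potentials attached to that algebra by Theorem~\ref{thmx:A}.
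\end{thmx}

\begin{rem}
The passage from a singularity to a category or an algebra is well understood.
Dyckerhoff \cite{Dyc} proved that $\MF(f)$ is smooth and proper and computed its
Hochschild cohomology. The description of its Hochschild cochains by polyvector
fields goes back to Preygel \cite{Pre}; see also \cite{DW}. The implications
(3)$\Rightarrow$(1) and ``only if'' above follow readily from these works.

Our contribution is the opposite direction. The earlier reconstruction results
that we know of start either from a category already known to come from a
hypersurface \cite{HK}, or from a generator with an exterior algebra of
endomorphisms \cite{Dyc,Efi}. Here the coordinates and the potential are
produced from finiteness conditions alone.
\end{rem}

\subsection{How the potential is found}

Let $A$ be smooth and proper with local cohomology. Formality replaces it by a
dg Gerstenhaber algebra $R$. The difficulty is that the commutative algebra $R$
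is \emph{not} the associative algebra underlying $A$, and is not smooth. We have
to show that its cotangent space $V$ is finite-dimensional and that the bracket
is nondegenerate on $V$. Since complexes are periodic, no connectivity argument
is available.

\emph{Step 1:} Point defects for $A$ are Poisson modules over $R$. We extend
formality to two framed pairs of pants, which identifies the fusion of defects
with $\otimes_R$ (Proposition~\ref{prop:formality}).

\emph{Step 2:} Smoothness of $A$ bounds the growth of fusion powers. Deligne's
argument with Schur functors \cite{Del} and Mathew's residue fields \cite{Mat}
then show that finite defects are perfect over $R$, and that $R$ is built from
its residue field in finitely many steps (Propositions~\ref{prop:perfect}
and~\ref{prop:nilpotent}).

\emph{Step 3:} We compute the fiber of one defect by Lie algebra homology. It
would vanish if the bracket had infinite rank on $V$, and it would be too large
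if the kernel were infinite-dimensional or contained an odd vector
(Proposition~\ref{prop:nondegenerate}). The vanishing is modelled on the
finiteness of the radical in rational homotopy theory \cite{FHJLT}.

\emph{Step 4:} A valuation argument removes the remaining kernel and shows that
the critical point is isolated. Darboux coordinates then give $R\simeq\PV(f)$
(Lemma~\ref{lem:isolated} and Proposition~\ref{prop:normal-form}).

\subsection{Conventions and notation}

\begin{itemize}
\item Complexes are $\mathbb Z/2$-graded over $k=\mathbb C$ unless stated
otherwise. Equivalently, they are dg modules over $k[u^{\pm1}]$ with $|u|=2$.
Their $\infty$-category is $\Ca$.
\item We write $H(M)$ for cohomology and $M^*$ for the $k$-linear dual. A complex
is \emph{finite} if $H(M)$ is finite-dimensional.
\item Tensor products and Homs are derived. We write $\thick(M)$ for the closure
of $M$ under shifts, cones and retracts.
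\item $\Ger$ is the operad of unital Gerstenhaber algebras. We fix a Drinfeld
associator and use it to identify $E_2$-algebras with dg $\Ger$-algebras
\cite{Tam}.
\item Cofibrant algebras are always taken to be cell algebras.
\end{itemize}

\section{Background on point defects}

\subsection{Defects for an $E_2$-algebra}

Radial stacking makes $U_A$ an associative algebra, and a radial strip gives an
algebra map $A\to U_A$. By the cone theorem \cite[Theorem~C]{KSW}, pointed
$U_A$-modules are the constructible extensions of $A$ from
$\mathbb R^2\setminus\{0\}$ over the origin. We put $\Za:=\Mod_{U_A}$. This is
the category of operadic $A$-modules, and it is the Drinfeld center of the
monoidal category $\Mod_A$; see \cite[Sections~3 and~4]{Fra} and \cite{BFN}. Its
unit is $A$. Its tensor product $\boxtimes$ is given by factorization homology
over the planar pair of pants, and is $\otimes_A$ on underlying modules.

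\begin{lemma}\label{lem:defects}
Let $A$ be a smooth and proper $E_2$-algebra.
\begin{enumerate}
\item $U_A$ is finite.
\item For each finite $M\in\Za$ there is a constant $c$ such that
$\dim H(M\boxtimes N)\le c\dim H(N)$ for all $N\in\Za$.
\item Every finite $M\in\Za$ is dualizable, with finite dual $M^\vee$.
\item $U_A\otimes_AX\ne0$ for every nonzero finite left $A$-module $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By excision \cite{AF}, $U_A$ is a tensor product over $A\otimes A^{\op}$ of the
diagonal bimodule with a twist of itself. This gives (1). Finite modules over a
smooth algebra are perfect, which gives (2).

For (3), view $M$ as a bimodule endofunctor of $\Mod_A$. Its underlying module
is perfect, so it has continuous adjoints on both sides. These are again bimodule
functors because $\Mod_A$ is rigid \cite[Chapter~1, Section~9.3]{GR}.

For (4), we have $\Hom_{U_A}(U_A\otimes_AX,A)=\Hom_A(X,A)$, and this is nonzero
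because $X$ is perfect and nonzero.
\end{proof}

\subsection{Poisson modules}

Let $R$ be a cofibrant $\Ger$-algebra. It is a cell commutative algebra on the
Lie words in its generators, ordered by their multisets of letters. The module
$L:=\Omega^1_R[1]$ is a dg Lie algebroid with anchor $da\mapsto\{a,-\}$. Let $U$
be its enveloping algebra. Left $U$-modules are the operadic $R$-modules.

We use the following standard facts \cite{Rin}. The order filtration $F_jU$ has
associated graded $\Sym_RL$, so $U$ is semifree over $R$ on either side. The
Leibniz rule makes $\otimes_R$ a symmetric monoidal structure on $U$-modules,
with unit $R$ and internal Hom given by $\Hom_R$. By adjunction,
\begin{equation}\label{eq:tensor-identity}
  (U\otimes_RX)\otimes_RM\simeq U\otimes_R(X\otimes_RM)
\end{equation}
for an $R$-module $X$ and a $U$-module $M$. We write $U^r$ for $U$ with $R$
acting by \emph{right} multiplication.

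The next statement is proved in Appendix~\ref{app:formality}.

\begin{prop}\label{prop:formality}
Suppose that $R$ corresponds to the $E_2$-algebra $A$.
\begin{enumerate}
\item There is an equivalence $U\simeq U_A$. Under it, $R$ corresponds to $A$,
and $\otimes_R$ corresponds to $\boxtimes$ as a functor $\Za\times\Za\to\Za$.
\item We have $U^r\otimes_RU^r\simeq U_A\otimes_AX$ for a left $A$-module $X$
with underlying complex $U_A$.
\end{enumerate}
\end{prop}

\begin{war}
Part (1) does not match the associativity constraints. So dualizability for
$\boxtimes$ does not formally give dualizability for $\otimes_R$. We prove the
latter in Proposition~\ref{prop:perfect}.
\end{war}

\begin{lemma}\label{lem:derivations}
There is a fiber sequence
$\Hom_U(R,R)[1]\to R[1]\to\Der_{\Ger}(R)$ whose second map is
$a\mapsto\{a,-\}$. The same holds for $\mathbb Z$-graded algebras.
\end{lemma}

\begin{proof}
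The map $a\mapsto\{a,-\}\in U$ is a $\Ger$-derivation. It induces a map from the
shifted module of operadic differentials to $\ker(U\to R)$. Let $X$ be the space
of generators of $R$. Then $U=R\otimes T(X[1])$ as a graded vector space, and
both modules are $U\otimes X[1]$. So the map is an isomorphism. Now apply
$\Hom_U(-,R)$.
\end{proof}

\section{The toolbox}

Throughout this section, $R$ is a cofibrant commutative dg algebra such that
$H(R)$ is finite-dimensional and local.

\subsection{The residue field}

We need the following special case of Mathew's existence, nilpotence and thick
subcategory theorems.

\begin{thm}[{\cite[Theorems~1.2--1.4]{Mat}}]\label{thm:mathew}
There is a map of commutative dg algebras $\eps\colon R\to k$. For any such map:
\begin{enumerate}
\item if $S$ is a nonzero algebra in $R$-modules, then $k\otimes_RS\ne0$;
\item if $M$ is a nonzero perfect $R$-module, then $R\in\thick(M)$.
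\end{enumerate}
\end{thm}

Fix $\eps$, with kernel $\mf$. Write $R=\Sym W$ with $W\subset\mf$, let $d_1$ be
the linear part of the differential, and put
\[
  V:=H(W,d_1).
\]
At this point $V$ may be infinite-dimensional. If $R$ is a $\Ger$-algebra, then
$B(a,b):=\eps\{a,b\}$ is an odd $d_1$-invariant pairing on $W$, symmetric up to
sign. It induces a pairing $B$ on $V$.

\subsection{The loop group}

Choose a cell commutative $R$-algebra $\tk$ resolving $k$. The dg Lie algebra
$\tilde\gf:=\Der_R(\tk)$ acts on $\tk\otimes_RM$ for every $R$-module $M$. Put
$\gf:=H(\tilde\gf)$. A functional $\theta\in V^*$ is represented by a derivation
$R\to k$, so it defines an extension of $R$-modules $k_\theta$ of $k$ by a shift
of $k$.

\begin{lemma}\label{lem:loop}
\begin{enumerate}
\item $H(k\otimes_Rk)$ is the coordinate ring $k[G]$ of a pro-unipotent
supergroup $G$. It is free commutative, and $\gf\cong(V[1])^*$ acts on it as the
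Lie algebra of invariant vector fields.
\item The action of $\gf$ on $H(k\otimes_RM)$ is locally finite. The element
given by $\theta$ acts, up to sign, as the connecting map of
$k_\theta\otimes_RM$.
\item If $\kf\subset\gf$ is a finite-dimensional subalgebra, then
$H_j(\kf;k[G])=0$ for $j\ne\dim\kf_{\mathrm{even}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bar construction shows that $H(k\otimes_Rk)$ is a conilpotent
commutative Hopf algebra. In characteristic zero such an algebra is free. Hence
$k\otimes_Rk$ is equivalent to a free commutative dg algebra, and its
indecomposables form its cotangent space $V[1]$. Derivations of the first factor
of $\tk\otimes_R\tk$ commute with the coaction on the second, so they induce
invariant vector fields. Evaluation at the identity is the isomorphism
$\gf\cong H(\Der_R(\tk,k))=(V[1])^*$.

(2) Every module is a filtered colimit of perfect ones, which gives local
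finiteness. Lift $\theta$ to a closed derivation $R\to\tk$ and extend it to a
derivation $\tilde\theta$ of $\tk$, not necessarily closed. Then
$[d,\tilde\theta]$ is the corresponding element of $\tilde\gf$, and its cone is
a resolution of $k_\theta$.

(3) The algebra $\kf$ embeds in the Lie algebra of a finite-dimensional
unipotent quotient of $G$. That quotient is a trivial $\exp(\kf)$-torsor over an
affine base, so $G$ is a trivial torsor as well. Thus $k[G]$ is a sum of copies
of $k[\exp\kf]$. The Hochschild--Serre spectral sequence for a central series
reduces the claim to $\partial_t$ acting on $k[t]$. Its homology lies in degree
$1$ for even $t$ and in degree $0$ for odd $t$.
\end{proof}

\subsection{Completion}

\begin{defn}
An $R$-module is \emph{trivial} if it is a complex on which $R$ acts through
$\eps$. We call $R$ \emph{nilpotent} if it lies in the thick subcategory
generated by the trivial modules.
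\end{defn}

\begin{lemma}\label{lem:completion}
If $R$ is nilpotent, then $R\to\hat R:=\lim_nR/\mf^n$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The modules $M$ with $M\simeq\lim_n(R/\mf^n\otimes_RM)$ form a thick
subcategory. So it suffices to treat a trivial module $X$, which we may take to
have zero differential. The $\mf$-adic filtration on the completion of
$\tk\otimes X$ has first page $\Sym V\otimes k[G]\otimes X$.

On $\Sym V\otimes k[G]$ the differential is a derivation. By
Lemma~\ref{lem:loop}(2), the components of its restriction
$k[G]\to V\otimes k[G]$ are the invariant vector fields. These trivialize the
cotangent bundle of $G$. Hence $\Sym V\otimes k[G]$ is the de Rham complex of
the free algebra $k[G]$, and the second page is $X$. The filtration is complete,
so the claim follows.
\end{proof}

\begin{lemma}\label{lem:minimal}
Suppose that $V$ is finite-dimensional.
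\begin{enumerate}
\item There is a lift of $V$ to $\hat R$ generating a closed dg subalgebra
$D=k[[V]]$. Its differential has no linear part, and $D\to\hat R$ is a
quasi-isomorphism.
\item Suppose also that $R$ is a $\Ger$-algebra and that $B$ is nondegenerate on
$V$. Then the lift can be chosen so that $\{v,w\}=B(v,w)$ for all $v,w\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Split $W=V\oplus W'$ as a complex, with $W'$ acyclic. Let $J\subset\Sym W$
be the ideal generated by $W'$; it is $d_1$-acyclic. Suppose that we have lifts
with
\[
  dv=p(v)+e(v),\qquad p(v)\in D\cap\mf^2,\quad e(v)\in\mf^j,
\]
where $j\ge2$. By changing $p$ we may assume that the degree $j$ part
$\bar e(v)$ lies in $J$. We have $d\,p(v)\in D+\mf^{j+1}$. So $d^2v=0$ gives
$d_1\bar e(v)\in\Sym^jV\cap J=0$. Write $\bar e(v)=d_1y(v)$ and replace $v$ by
$v-y(v)$. This raises $j$, and the process converges. The resulting inclusion is
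a quasi-isomorphism on associated graded algebras, hence a quasi-isomorphism.

(2) This is a dg version of Weinstein's splitting theorem \cite{Wei}. Since
$\{\mf^a,\mf^b\}\subset\mf^{a+b-2}$, the bracket extends to $\hat R$. Take
$W'=V^\perp$. On the associated graded, the operators $\{v,-\}$ are then the
partial derivatives along $V$.

By the Jacobi identity, the leading term of $\{v,w\}-B(v,w)$ is a closed
$2$-form along $V$. The Poincar\'e lemma lets us remove it by a correction of
the lifts. In the limit we obtain $\{v,w\}=B(v,w)$.

Now repeat the induction of (1), keeping these relations. The equation
$d\{v,w\}=0$ says that $\bar e$ is a closed $1$-form along $V$. So
$\bar e(v)=\{Y,v\}$ for a unique $Y\in\Sym^{>0}V\otimes\Sym^{>0}W'$ of degree
$j+1$. From $d_1\bar e=0$ we get $d_1Y=0$, and hence $Y=d_1Y'$. The required
correction is made by $\exp(\mp\{Y',-\})$. This converges because $Y'\in\mf^3$,
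and it preserves brackets.
\end{proof}

\subsection{Isolated critical points}

Write $D=k[[x]][\xi]$, where the $x_i$ are a basis of $V_{\mathrm{even}}$ and
the $\xi_j$ are a basis of $V_{\mathrm{odd}}$.

\begin{lemma}\label{lem:isolated}
Suppose that $R$ is nilpotent and $V$ is finite-dimensional. Then the series
$(d\xi_j)|_{\xi=0}$ generate an ideal of finite colength in $k[[x]]$. In
particular $\dim V_{\mathrm{odd}}\ge\dim V_{\mathrm{even}}$.
\end{lemma}

\begin{proof}
Otherwise these series vanish on a nonconstant formal curve. Sending $\xi$ to
$0$, we get a map of dg algebras
\[
  \eta\colon D\to k[[t]],\qquad \eta=\eps+t^a\theta+O(t^{a+1}),
\]
with $a\ge1$ and $0\ne\theta\in V_{\mathrm{even}}^*$. Consider the exact functor
$\Phi(M):=\lim_n(k[t]/t^n\otimes_DM)$.

Let $X$ be a trivial module. Compute $\Phi(X)$ with a semifree resolution and
apply the perturbation lemma in $t$. By Lemma~\ref{lem:loop}(2) we obtain
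\[
  \Phi(X)\simeq\bigl((k[G]\otimes H(X))[[t]],\ t^a\delta\bigr),
  \qquad \delta\equiv\pm\theta\pmod t .
\]
Here $\delta^2=0$, so $\theta$ spans an odd abelian subalgebra of $\gf$. By
Lemma~\ref{lem:loop}(3), $\ker\theta=\operatorname{im}\theta$ on $k[G]$. By
completeness $\delta$ is acyclic too. Therefore $t^a$ annihilates $H(\Phi(X))$.

Thus $\Phi(-)[t^{-1}]$ kills all trivial modules. We have $D\simeq R$ by
Lemmas~\ref{lem:completion} and~\ref{lem:minimal}, so by nilpotence it kills
$D$. But $\Phi(D)[t^{-1}]=k((t))$, a contradiction. The last claim follows from
Krull's height theorem.
\end{proof}

\begin{prop}\label{prop:normal-form}
Let $R$ be a nilpotent $\Ger$-algebra as above, with $V$ finite-dimensional and
$B$ nondegenerate. Then $R\simeq\PV(f)$, where $f$ vanishes to order at least
$3$ and has an isolated critical point.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:completion} and~\ref{lem:minimal}(2) we may replace $R$ by
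$D$, with the Schouten bracket. The differential is a derivation of the bracket
and has no constant or linear part. So it equals $\{S,-\}$ for an even
$S\in\mf^3$ with $\{S,S\}=0$. Put $f:=S|_{\xi=0}$. Its partial derivatives are,
up to sign, the series of Lemma~\ref{lem:isolated}. Hence its critical point is
isolated, and the Koszul differential $\{f,-\}$ is exact in positive
$\xi$-degrees.

Let $S_{2j}$ be the lowest term of $S-f$ in $\xi$-degree. Then
$\{f,S_{2j}\}=0$, so $S_{2j}=\{f,Y\}$ with $Y$ of $\xi$-degree $2j+1$. The
derivation $\{Y,-\}$ raises the $\xi$-degree and is therefore nilpotent. The
automorphism $\exp(\pm\{Y,-\})$ removes $S_{2j}$. After finitely many steps
$S=f$.
\end{proof}

\section{Finiteness tools}

In this section $A$ is a smooth and proper $E_2$-algebra with local cohomology,
and $R$ is a corresponding cofibrant $\Ger$-algebra. We verify the hypotheses of
Proposition~\ref{prop:normal-form}.

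We identify $\Za$ with $\Mod_U$ and equip it with the \emph{symmetric} product
$\otimes_R$. Let $\Za_0\subset\Za$ consist of the finite modules. By
Lemma~\ref{lem:defects} and Proposition~\ref{prop:formality}, $\Za_0$ contains
$U$ and is closed under $\otimes_R$. Internal Homs depend only on the tensor
bifunctor. So there are an anti-equivalence $M\mapsto M^\vee$ of $\Za_0$ and
equivalences
\begin{equation}\label{eq:abstract-dual}
  \Hom_R(M,N)\simeq M^\vee\otimes_RN,
\end{equation}
natural in $M\in\Za_0$ and $N\in\Za$.

\subsection{The fiber functor}

The functor $\eps^*:=k\otimes_R-\colon\Za\to\Ca$ is symmetric monoidal. Let
$\eps_*$ be its right adjoint, and put $\omega:=H\circ\eps^*$.

\begin{lemma}\label{lem:fiber}
For $M\in\Za_0$ the space $\omega(M)$ is finite-dimensional. It vanishes only if
$M=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:defects}(2) we have $\dim H(M^{\otimes_Rm})\le c^m$ for some
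$c$ and all $m\ge1$. For large $m$, the group $\Sigma_m$ has an irreducible
representation of dimension greater than $c^m$. The corresponding Schur functor
kills $M$, so it kills $\omega(M)$. No Schur functor kills an
infinite-dimensional super vector space.

If $\omega(M)=0$, then $k\otimes_R\Hom_R(M,M)=0$ by \eqref{eq:abstract-dual}.
Theorem~\ref{thm:mathew}(1) gives $\Hom_R(M,M)=0$, so $M=0$.
\end{proof}

The object
\[
  Q:=\eps_*k=(k\otimes_RU)^*
\]
is a commutative algebra in $\Za$, and it is finite by Lemma~\ref{lem:fiber}. It
represents $\omega(-)^*$. Let $E$ be the algebra of graded natural endomorphisms
of $\omega$ on the homotopy category of $\Za_0$. By the Yoneda lemma
$E=\omega(Q)^*$, and the natural endomorphisms of
$(M,N)\mapsto\omega(M)\otimes\omega(N)$ form the algebra $E\otimes E$. Since
$\omega$ is symmetric monoidal, $E$ is a cocommutative bialgebra. Its coproduct
is dual to the product of $\omega(Q)$.

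\begin{lemma}\label{lem:local}
The finite-dimensional algebra $E$ is local.
\end{lemma}

\begin{proof}
The order filtration makes $k\otimes_RU$ a conilpotent coalgebra. So $H(Q)$ is
local, and $Q$ has an augmentation extending $\eps$. We have
\[
  (k\otimes_RQ)\otimes_Qk\simeq k\otimes_Rk,
\]
and $k[G]$ has no nontrivial idempotents. By Theorem~\ref{thm:mathew}(1) for
$Q$, every nonzero factor of $k\otimes_RQ$ stays nonzero after applying
$-\otimes_Qk$. Hence $\omega(Q)$ has no nontrivial idempotents, so it is local.

Thus $E$ is an irreducible cocommutative bialgebra. By the Milnor--Moore theorem
\cite{MM} it is the enveloping algebra of its primitives. Being
finite-dimensional, it is an exterior algebra.
\end{proof}

\begin{prop}\label{prop:perfect}
Every $M\in\Za_0$ is dualizable for $\otimes_R$. In particular it is a perfect
$R$-module.
\end{prop}

\begin{proof}
Consider the canonical map $\Hom_R(M,R)\otimes_RN\to\Hom_R(M,N)$ for
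$M,N\in\Za_0$. Apply $\omega$ and use \eqref{eq:abstract-dual} on both sides. We
get a natural endomorphism of $\omega(M^\vee)\otimes\omega(N)$, that is, an
element of the local algebra $E\otimes E$. It acts invertibly on the
one-dimensional module given by $M=N=R$, so it is invertible. By
Lemma~\ref{lem:fiber} the canonical map is an equivalence. The case $N=M$ says
that $M$ is dualizable.
\end{proof}

\subsection{Nilpotence}

We compare the coinduced module $Q$ with the induced module $P:=U\otimes_Rk$.

\begin{prop}\label{prop:nilpotent}
We have $\omega(P)\ne0$, and $P$ is a retract of a sum of shifts of $Q$.
Moreover $R$ is nilpotent.
\end{prop}

\begin{proof}
We first show $P\ne0$. The $R$-module $Q$ is perfect and nonzero, so
$R\in\thick(Q)$ by Theorem~\ref{thm:mathew}(2). The dual $(U^r)^*$ is a finite
left $U$-module, hence perfect over $R$, hence in $\thick(Q)$. Dualizing gives
$U^r\in\thick(k\otimes_RU)$, with $R$ acting on the right. The order filtration
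of $k\otimes_RU$ has trivial quotients. So $U^r$ lies in the localizing
subcategory generated by $k$.

If $P=U^r\otimes_Rk$ vanished, then so would $U^r\otimes_RU^r$. This contradicts
Proposition~\ref{prop:formality}(2) and Lemma~\ref{lem:defects}(4).

Since $\eps^*U$ is finite, we have $\eps_*X\simeq Q\otimes X$ for all $X\in\Ca$.
The projection formula $Q\otimes_RM\simeq\eps_*\eps^*M$ holds for dualizable
$M$. So it holds for the generator $U$, and then for all $M$. Combining it with
\eqref{eq:tensor-identity} gives
\[
  P\otimes\eps^*Q\ \simeq\ P\otimes_RQ\ \simeq\ Q\otimes\eps^*P .
\]
The left side is nonzero. Hence $\eps^*P\ne0$, and $P$ is a retract of a sum of
shifts of $Q$. Also $Q$ is a retract of a finite sum of shifts of $P$.

As an $R$-module, $P$ is the union of the modules $F_jU\otimes_Rk$. Each of
these is a finite extension of trivial modules. Since $Q$ is perfect over $R$,
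it is a retract of a finite sum of shifts of one of them. As $R\in\thick(Q)$, we
conclude that $R$ is nilpotent.
\end{proof}

\subsection{The bracket is nondegenerate}

\begin{constr}
Let $\tilde\hf$ be the pullback of the Lie algebroid $L$ to $\tk$. It consists
of the pairs $(\ell,\delta)\in(\tk\otimes_RL)\times\Der_k(\tk)$ such that
$\delta|_R$ is the anchor of $\ell$. There is an exact sequence of
$\tilde\gf$-modules
\begin{equation}\label{eq:isotropy}
  0\to\tilde\gf\to\tilde\hf\to\tk\otimes_RL\to0,
\end{equation}
whose first map is a map of dg Lie algebras. Its connecting map is, up to shift
and sign, $B\colon V\to V^*$. For every $U$-module $M$, the Lie algebra
$\tilde\hf$ acts on $\tk\otimes_RM$ by
\[
  (\ell,\delta)(a\otimes m)=\delta(a)\otimes m\pm a\,\ell(m).
\]
So $\hf:=H(\tilde\hf)$ acts naturally on $\omega(M)$.
\end{constr}

\begin{prop}\label{prop:nondegenerate}
The space $V$ is finite-dimensional, and $B$ is nondegenerate.
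\end{prop}

\begin{proof}
Let $V_0$ be the kernel of $B$, and put $\kf:=\ker(\gf\to\hf)$. By
\eqref{eq:isotropy}, $\kf$ is isomorphic to $V/V_0$, and the cokernel of
$\gf\to\hf$ is $V_0[1]$.

The action of $\tilde\hf$ gives a map
\[
  U(\tilde\hf)\otimes_{U(\tilde\gf)}(\tk\otimes_R\tk)
  \longrightarrow\tk\otimes_RU\otimes_R\tk\simeq\eps^*P .
\]
It respects the order filtrations. On associated graded complexes it is
\[
  \Sym_k(\tk\otimes_RL)\otimes_k(\tk\otimes_R\tk)\longrightarrow
  \Sym_{\tk}(\tk\otimes_RL)\otimes_{\tk}(\tk\otimes_R\tk),
\]
which is a quasi-isomorphism because $\tk\simeq k$. By the
Poincar\'e--Birkhoff--Witt theorem, the source computes the derived tensor
product and enveloping algebras commute with cohomology. We obtain a convergent
K\"unneth spectral sequence of $\hf$-modules
\begin{equation}\label{eq:kunneth}
  \Tor_j^{U(\gf)}\bigl(U(\hf),k[G]\bigr)
  =U(\hf)\otimes_{U(\gf/\kf)}H_j(\kf;k[G])\ \Longrightarrow\ \omega(P).
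\end{equation}

Suppose that $\kf$ is infinite-dimensional. The pairing on $V/V_0$ is odd and
nondegenerate, so $\kf_{\mathrm{even}}$ is infinite-dimensional too. As a
$\gf$-module, $\kf$ is a quotient of a shift of $H(k\otimes_RL)$. By
Lemma~\ref{lem:loop}(2) it is a filtered union of finite-dimensional ideals of
$\gf$. Their even dimensions tend to infinity. Lemma~\ref{lem:loop}(3) then
gives $H_j(\kf;k[G])=0$ for all $j$. So $\omega(P)=0$, contradicting
Proposition~\ref{prop:nilpotent}.

Hence $\kf$ is finite-dimensional. By Lemma~\ref{lem:loop}(3), the spectral
sequence \eqref{eq:kunneth} is concentrated in a single degree $j$. Therefore
$\omega(P)$ is induced from a nonzero $\gf/\kf$-module. In particular it has a
cyclic $\hf$-submodule containing a copy of $\Sym(V_0[1])$.

On the other hand $P$ is a retract of a sum of shifts of $Q$, and $\omega(Q)$ is
finite-dimensional. So $\hf$ acts locally finitely on $\omega(P)$. It follows
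that $\Sym(V_0[1])$ is finite-dimensional, which means that $V_0$ is
finite-dimensional and even.

Thus $V$ is finite-dimensional, with
$\dim V_{\mathrm{even}}=\dim V_{\mathrm{odd}}+\dim V_0$. Since $R$ is nilpotent,
Lemma~\ref{lem:isolated} forces $V_0=0$.
\end{proof}

\section{Main theorems and applications}

\subsection{The center of a category of matrix factorizations}

For a presentable $\Ca$-linear category $\Ma$, let $\End(\Ma)$ be its monoidal
category of continuous linear endofunctors. Its Hochschild cochains
$Z(\Ma):=\End(\mathrm{id}_\Ma)$ form an $E_2$-algebra. There is a monoidal
functor $\Mod_{Z(\Ma)}\to\End(\Ma)$, which is an equivalence when the identity
is a compact generator \cite[Sections~4.8.5 and~7.1.2]{HA}.

Let $f\in O:=k[[x]]$ have an isolated critical point, and put
$\Na_f:=\operatorname{Ind}\MF(f)$. We use the following results of Dyckerhoff
\cite{Dyc}.
\begin{itemize}
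\item $\Na_f$ is smooth and proper, and the stabilized residue field is a compact
generator.
\item $\Na_f\otimes\Na_g\simeq\Na_{f(x)+g(y)}$ and
$\End(\Na_f)\simeq\Na_{f(y)-f(x)}$. The identity functor is the stabilized
diagonal.
\item The action of $O$ induces an isomorphism $\Jac(f)\cong H(Z(\Na_f))$.
\end{itemize}

The next statement is essentially known \cite{Pre,DW}. We give a proof because
we need it for our fixed formality map.

\begin{prop}\label{prop:center}
There is an equivalence of $E_2$-algebras $Z(\Na_f)\simeq A_f$.
\end{prop}

\begin{proof}
In this proof we use $\mathbb Z$-gradings. Let $\Pi:=O[\xi]$, with $|\xi_i|=1$,
zero differential and the Schouten bracket.

We first compute the derived derivations of $\Pi$. The Spencer resolution
identifies $\Hom_U(\Pi,\Pi)$ with the complex of derived multiderivations of
$\Pi$. Since $\Pi$ is complete, these are the continuous multiderivations. The
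nondegenerate bracket identifies them with the formal de Rham complex, which has
cohomology $k$. By Lemma~\ref{lem:derivations}, every class of derived
$\Ger$-derivations of $\Pi$ is therefore an inner derivation. This has three
consequences.
\begin{enumerate}
\item[(a)] The higher Andr\'e--Quillen cohomology of $\Pi$ vanishes. So every dg
$\Ger$-algebra with cohomology $\Pi$ is formal \cite[Section~4]{Hin}.
\item[(b)] There are no nonzero classes in degrees below $-1$.
\item[(c)] A class is determined by its action on $\Pi$.
\end{enumerate}

Write $f=\sum x_iw_i$. On $O[\theta_1,\dots,\theta_r]$, with $|\theta_i|=-1$,
put $\delta_0=\sum x_i\partial_{\theta_i}$ and $\delta_1=\sum w_i\theta_i$. Then
$[\delta_0,\delta_1]=f$. Let
\[
  \Lambda_f:=\bigl(\End_O(O[\theta])[u],\ [\delta_0+u\delta_1,-]\bigr).
\]
Inverting $u$ gives the endomorphism algebra of the stabilized residue field.
Setting $u=0$ gives $\End_O(k)$, whose Hochschild cohomology is the Gerstenhaber
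algebra $\Pi$.

Let $R_f$ be a cofibrant $\Ger$-model over $k[u]$ for the Hochschild cochains of
$\Lambda_f$ over $k[u]$. It is $u$-complete, because $\Lambda_f$ is. By (a) there
is a quasi-isomorphism $R_f/u\to\Pi$ inducing the identity on cohomology. The
Bockstein of $R_f$ is the bracket with the Hochschild cocycle $[\delta_1,-]$. The
$0$-cochain $\delta_1$ shows that this cocycle is cohomologous to $\pm f$. The
sign is universal, and we fix conventions so that the Bockstein is $\{f,-\}$.

We now lift $R_f\to\Pi$ to $(\Pi[u],u\{f,-\})$, one power of $u$ at a time. The
$n$-th obstruction is a class of derivations of degree $1-2n$. For $n=1$ it acts
as the difference of the two Bocksteins, so it vanishes by (c). For $n\ge2$ it
vanishes by (b). The resulting map is a quasi-isomorphism by completeness.

Hence $R_f[u^{-1}]\simeq\PV(f)$. Base change of centers gives an $E_2$-map
$A_f\to Z(\Na_f)$. On cohomology it is a map of $O$-algebras
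$\Jac(f)\to\Jac(f)$, so it is an equivalence.
\end{proof}

\begin{lemma}\label{lem:morita}
Let $\Na=\Mod_\Lambda$ for a nonzero finite algebra $\Lambda$, and put
$\Ta:=\End(\Na)\simeq\Na\otimes\Na^\vee$. Then evaluation
$\Na^\vee\otimes_\Ta\Na\to\Ca$ is an equivalence. In other words, $\Na$ is a
Morita equivalence between $\Ta$ and $\Ca$.
\end{lemma}

\begin{proof}
After tensoring with $\Na$, the functor becomes the equivalence
$\Ta\otimes_\Ta\Na\to\Na$. Tensoring with $\Na$ means passing to
$\Lambda$-modules. So the unit and counit of the adjunction given by evaluation
are equivalences on all objects $\Lambda\otimes X$. Every $X$ is a retract of
$\Lambda\otimes X$.
\end{proof}

\begin{cor}\label{cor:examples}
There is a monoidal equivalence $\Mod_{A_f}\simeq\End(\Na_f)$. The algebra $A_f$
is fully dualizable and invertible, and $\Hom_{U_{A_f}}(A_f,A_f)\simeq k$.
\end{cor}

\begin{proof}
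The residue field of $k[[x,y]]$ is obtained from the diagonal by taking the cones
of $x_1,\dots,x_r$. So the identity is a compact generator of $\End(\Na_f)$.
Together with Proposition~\ref{prop:center}, this gives the equivalence. It also
shows that $A_f$ is smooth and proper.

By Lemma~\ref{lem:morita}, the Drinfeld center of $\Mod_{A_f}$ is $\Ca$. So
$A_f$ is a compact generator of the $U_{A_f}$-modules with endomorphisms $k$.
Thus \eqref{eq:criterion} holds, and $U_{A_f}\simeq\End_k(A_f)$.

By \cite[Corollary~A]{SSS}, a fully dualizable $A$ is invertible exactly when
the canonical maps
\[
  k\to\Hom_{U_A}(A,A),\qquad A\otimes A^{\op}\to Z(\Mod_A),\qquad
  U_A\to\End_k(A)
\]
are equivalences. We have checked the first and the third. The second is the
K\"unneth equivalence for $Z(\Na_f\otimes\Na_f^\vee)$.
\end{proof}

\subsection{Classification of smooth and proper $E_2$-algebras}

\begin{thm}\label{thm:main}
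An $E_2$-algebra $A$ in $\Ca$ is smooth and proper if and only if it is fully
dualizable, if and only if $A\simeq A_{f_1}\times\dots\times A_{f_s}$ for series
$f_i$ of order at least $3$ with isolated critical points. The $f_i$ are unique
up to order and changes of coordinates, and $A$ is invertible exactly when $s=1$.
\end{thm}

\begin{proof}
Let $A$ be smooth and proper. The idempotents of $H(A)$ split it into finitely
many $E_2$-algebras with local cohomology, and these are again smooth and proper.
By Propositions~\ref{prop:nilpotent} and~\ref{prop:nondegenerate}, each factor
satisfies the hypotheses of Proposition~\ref{prop:normal-form}. So each factor
is some $A_f$.

Conversely, the Drinfeld center of a finite product is the product of the
centers. By Corollary~\ref{cor:examples}, a product of $s$ algebras $A_{f_i}$
therefore satisfies \eqref{eq:criterion} and has $\Hom_{U_A}(A,A)\simeq k^s$.
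This gives full dualizability and the claim about invertibility. A fully
dualizable algebra is smooth and proper by \eqref{eq:criterion}.

It remains to show that $A_f$ determines $f$. We view complexes as dg modules
over $k[u^{\pm1}]$. On a cofibrant $\Ger$-algebra $R$, the derivation
$u\partial_u$ of the ground ring extends to a $\Ger$-derivation $\nabla$ of
degree zero. The Kodaira--Spencer class
\[
  [\nabla,d]\in H^1(\Der_{\Ger}(R))
\]
does not depend on $\nabla$ and is invariant under quasi-isomorphisms. Indeed,
for a map $p\colon R\to R'$, the difference $p\nabla-\nabla'p$ is a
$k[u^{\pm1}]$-linear derivation along $p$, and it is a homotopy between the two
classes.

The differential of $\PV(f)$ is $\{uf,-\}$, so its Kodaira--Spencer class is the
inner derivation of $uf$. By Lemma~\ref{lem:derivations} and
Corollary~\ref{cor:examples}, only constants have trivial inner derivation. An
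equivalence $A_f\simeq A_g$ thus induces an isomorphism $\Jac(f)\cong\Jac(g)$
taking $f$ to $g$ plus a constant. The constant is zero because both classes are
nilpotent.

The series $f$ and $g$ have the same number of variables, namely the embedding
dimension of this ring. Scherk's version of the Mather--Yau theorem says that an
isolated singularity is determined up to right equivalence by its Jacobian ring
together with the class of the function; see \cite{Sch} and
\cite[Theorem~I.2.28]{GLS}. It applies to formal series by finite determinacy.
\end{proof}

\subsection{Recognizing matrix factorizations}

\begin{cor}\label{cor:splitting}
Let $\Ma$ be a presentable $\Ca$-linear category such that $Z(\Ma)$ is smooth and
proper, and write $Z(\Ma)\simeq\prod_iA_{f_i}$. Then
$\Ma\simeq\prod_i\Na_{f_i}\otimes\Da_i$ for presentable $\Ca$-linear categories
$\Da_i$.
\end{cor}

\begin{proof}
The idempotents of $Z(\Ma)$ split $\Ma$, so we may assume $Z(\Ma)\simeq A_f$. By
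Corollary~\ref{cor:examples}, $\Ma$ is a module over
$\Ta=\End(\Na_f)\simeq\Na_f\otimes\Na_f^\vee$. Hence
\[
  \Ma\simeq\Ta\otimes_\Ta\Ma\simeq\Na_f\otimes\Da,
  \qquad \Da:=\Na_f^\vee\otimes_\Ta\Ma.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:recognition}
Let $\Ma$ be the module category of a nonzero smooth and proper $2$-periodic dg
category. The identity functor generates $\End(\Ma)$ if and only if
$\Ma\simeq\Na_g$ for some $g$ with an isolated critical point.
\end{thm}

\begin{proof}
The ``if'' direction is part of Corollary~\ref{cor:examples}. Conversely, suppose
that the identity generates. It is compact because $\Ma$ is smooth. So
$\Mod_A\simeq\End(\Ma)\simeq\Ma\otimes\Ma^\vee$ for $A:=Z(\Ma)$, and $A$ is
smooth and proper.

The ring $H(A)$ is local. Otherwise $\Ma=\Ma_1\times\Ma_2$ with nonzero factors,
and the functors $\Ma_1\to\Ma_2$ would be orthogonal to the identity. By
Theorem~\ref{thm:main} we get $A\simeq A_f$. Hence there are monoidal
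equivalences
\[
  \Ta:=\End(\Na_f)\simeq\Mod_A\simeq\End(\Ma).
\]
By Lemma~\ref{lem:morita}, both $\Na_f$ and $\Ma$ are Morita equivalences between
$\Ta$ and $\Ca$. So in the splitting $\Ma\simeq\Na_f\otimes\Da$ of
Corollary~\ref{cor:splitting}, the factor $\Da=\Na_f^\vee\otimes_\Ta\Ma$ is
invertible.

Write $\Na_f=\Mod_\Lambda$ with $\Lambda$ finite. The forgetful functor
$\Ma\simeq\Mod_\Lambda(\Da)\to\Da$ has the continuous and conservative right
adjoint $\Lambda^*\otimes-$. So it takes a compact generator to a compact
generator. Thus $\Da=\Mod_C$ for an Azumaya algebra $C$ \cite[Section~3]{AG},
which means that $C$ is finite and nonzero with
$C\otimes C^{\op}\simeq\End_k(C)$.

It follows that $H(C)$ is a central simple superalgebra. By Wall's classification
\cite{Wal}, after replacing the generator by a summand we may assume that $H(C)$
is $k$ or the Clifford algebra on one odd generator. Both are separable, so $C$
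is formal. In the first case $\Ma\simeq\Na_f$. In the second case
$\Da\simeq\Na_{z^2}$ and $\Ma\simeq\Na_{f+z^2}$.
\end{proof}

\appendix

\section{Formality for two pairs of pants}\label{app:formality}

We prove Proposition~\ref{prop:formality} by restricting the formality maps of
Tamarkin \cite{Tam} and \v Severa \cite{Sev} to suitable subspaces.

\subsection{The right modules}

Let $\mathsf F(r)$ be the Fulton--MacPherson compactification of the space of $r$
distinct points in $\mathbb C$ modulo translations and dilations, with
$\mathsf F(0)=\mathsf F(1)=*$. This is a unital $E_2$-operad. Its framed version
is $\mathsf F^{\mathrm{fr}}(r)=\mathsf F(r)\times(S^1)^r$, with framing angles
$\varphi_i$. Using two marked labels $a,b$, define right $\mathsf F$-modules
\begin{align*}
  \mathsf U(r)&:=\mathsf F(1+r),\\
  \mathsf T(r)&:=\{\arg(z_b-z_a)=0\}\subset\mathsf F(2+r),\\
  \mathsf T'(r)&:=\{\arg(z_b-z_a)=\varphi_a=\varphi_b=0,\\
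  &\qquad\ \varphi_i=2\arg(z_i-z_a)+2\arg(z_i-z_b)\text{ for }1\le i\le r\}
  \subset\mathsf F^{\mathrm{fr}}(2+r).
\end{align*}
Composition at the marked labels makes $\mathsf U$ a monoid in right modules. It
gives $\mathsf T$ one left and two right actions of $\mathsf U$.

These are configuration space models for three framed surfaces: the standard
$\mathbb C\setminus\{0\}$, the standard $\mathbb C\setminus\{0,1\}$, and
\[
  \Sigma:=\bigl(\mathbb C\setminus\{0,1\},\ z^2(z-1)^2\partial_z\bigr).
\]
Their derived composites with $A$ over $C_*(\mathsf F)$ compute factorization
homology \cite{Sal,AF}. They give, in this order, the algebra $U_A$, the bimodule
defining $\boxtimes$, and $\int_\Sigma A$.

\begin{lemma}\label{lem:module-formality}
The zigzag of quasi-isomorphisms between $C_*(\mathsf F)$ and
$H_*(\mathsf F)=\Ger$ extends to zigzags between chains and homology for
$\mathsf T$ and $\mathsf T'$. These are compatible with all the structure above.
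\end{lemma}

\begin{proof}
Take as base points the parenthesized configurations on the real line, with all
framing angles zero. The fundamental groupoids of $\mathsf F^{\mathrm{fr}}$ then
form the operad of parenthesized ribbon braids \cite{Fre2,BHR}. The associator
maps this operad to $\exp\widehat{\mathfrak{ft}}$, inducing Malcev completion on
automorphism groups \cite{Sev}. Here $\mathfrak{ft}(m)$ is the Drinfeld--Kohno
Lie algebra on the $t_{ij}$, with central generators $s_i$ added. The map also
respects the removal of strands \cite[Chapter~10]{Fre2}. An associator has no
linear term, so a path is sent to
\begin{equation}\label{eq:linear-term}
  \exp\Bigl(\frac1{2\pi}\sum_{i<j}\Delta\arg(z_i-z_j)\,t_{ij}
  +\frac1{2\pi}\sum_i\Delta\varphi_i\,s_i+\text{commutators}\Bigr).
\end{equation}

Each of our spaces $X\subset\mathsf F^{\mathrm{fr}}(m)$ is cut out by linear
equations in the angles. Let $\mathfrak x\subset\mathfrak{ft}(m)$ be the ideal
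consisting of all commutators and the solutions of the same equations in weight
one. By \eqref{eq:linear-term}, the fundamental groupoid of $X$ maps to
$\exp\hat{\mathfrak x}$.

Rotating the framings, and for $\mathsf T$ and $\mathsf T'$ also the whole
configuration, splits $\mathsf F^{\mathrm{fr}}(m)$ as the product of $X$ and a
torus. The central elements $s_i$ and $\sum t_{ij}$ give the matching splitting
of $\mathfrak{ft}(m)$. So $X$ is aspherical. By the K\"unneth theorem, $X$
inherits two further properties from $\mathsf F^{\mathrm{fr}}(m)$. The map to
$\exp\hat{\mathfrak x}$ induces $H_*(X)\cong H_*(\mathfrak x)$, and
$H_p(\mathfrak x)$ is concentrated in weight $p$.

Tamarkin's zigzag passes from $C_*(X)$ to chains on the nerve of the groupoid,
then to the completed bar complex of $U(\mathfrak x)$, then to the
Chevalley--Eilenberg complex. It ends with the inclusion of the cycles whose
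weight equals their degree. By the previous paragraph, every step is a
quasi-isomorphism. Every step is also natural and lax symmetric monoidal. All our
structure maps are restrictions of compositions in $\mathsf F^{\mathrm{fr}}$, so
they are preserved.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:formality}}

The functor $-\circ_{\Ger}R$ on right modules is symmetric monoidal and preserves
colimits. As $R$ is cofibrant, it also preserves quasi-isomorphisms \cite{Fre1}.
By Lemma~\ref{lem:module-formality}, it therefore suffices to compute the
homology of our three modules. For the first one,
$H_*(\mathsf U)\circ_{\Ger}R$ is the operadic enveloping algebra $U$.

Next, $H_*(\mathsf T(r))$ is a subspace of $\Ger(2+r)$ of half the dimension,
since $\mathsf F(2+r)\cong\mathsf T(r)\times S^1$. It contains all products of
Lie words in which $a$ and $b$ lie in different factors. These already span a
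subspace of dimension $(r+2)!/2$, so they span $H_*(\mathsf T(r))$. Hence
\[
  H_*(\mathsf T)\circ_{\Ger}R=U\otimes_RU,
\]
where both factors carry their left $R$-structure. The two right actions are the
regular ones, and the left action is given by the Leibniz rule. This bimodule
defines $\otimes_R$, which proves (1).

Finally, the substitution $w=-1/z$ turns $z^2\partial_z$ into $\partial_w$. So
each puncture of $\Sigma$ is framed like the outer end of the standard annulus.
Thus $\Sigma$ consists of two standard annuli joined by a band between their
inner boundaries. Excision gives
\[
  \int_\Sigma A\simeq U_A\otimes_AX,
\]
where $X$ is the second copy of $U_A$, with $A$ acting along the band.

Excision also applies to the tautological $E_2$-algebra $C_*(\mathsf F)$ in right
modules. It presents $C_*(\mathsf T')$ as the corresponding relative tensor
product of two copies of $C_*(\mathsf U)$. On homology, both actions are right
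multiplication by the commutative algebra $\Ger$; a rotation of the framing along
the band acts trivially there. By the order filtration, $H_*(\mathsf U)$ is free
for this action. So $H_*(\mathsf T')$ is the underived relative tensor product,
and
\[
  \int_\Sigma A\simeq H_*(\mathsf T')\circ_{\Ger}R=U^r\otimes_RU^r .
\]
This proves (2). \qed

\begin{thebibliography}{FHJLT}

\bibitem[AF]{AF} D.~Ayala and J.~Francis, \emph{Factorization homology of
topological manifolds}, J. Topol. 8 (2015).

\bibitem[AG]{AG} B.~Antieau and D.~Gepner, \emph{Brauer groups and \'etale
cohomology in derived algebraic geometry}, Geom. Topol. 18 (2014).

\bibitem[BFN]{BFN} D.~Ben-Zvi, J.~Francis and D.~Nadler, \emph{Integral
transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math.
Soc. 23 (2010).

\bibitem[BHR]{BHR} P.~Boavida de Brito, G.~Horel and M.~Robertson, \emph{Operads
of genus zero curves and the Grothendieck--Teichm\"uller group}, Geom. Topol. 23
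(2019).

\bibitem[BV]{BV} P.~Bustillo Vazquez, \emph{Fully-dualizable and invertible
$\mathcal E_n$-algebras}, arXiv:2603.05688.

\bibitem[Del]{Del} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2
(2002).

\bibitem[DW]{DW} V.~Dolgushev and T.~Willwacher, \emph{Operadic twisting -- with
an application to Deligne's conjecture}, J. Pure Appl. Algebra 219 (2015).

\bibitem[Dyc]{Dyc} T.~Dyckerhoff, \emph{Compact generators in categories of
matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem[Efi]{Efi} A.~Efimov, \emph{Homological mirror symmetry for curves of
higher genus}, Adv. Math. 230 (2012).

\bibitem[FHJLT]{FHJLT} Y.~F\'elix, S.~Halperin, C.~Jacobsson, C.~L\"ofwall and
J.-C.~Thomas, \emph{The radical of the homotopy Lie algebra}, Amer. J. Math. 110
(1988).

\bibitem[Fra]{Fra} J.~Francis, \emph{The tangent complex and Hochschild
cohomology of $E_n$-rings}, Compos. Math. 149 (2013).

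\bibitem[Fre1]{Fre1} B.~Fresse, \emph{Modules over operads and functors},
Lecture Notes in Math. 1967, Springer, 2009.

\bibitem[Fre2]{Fre2} B.~Fresse, \emph{Homotopy of operads and
Grothendieck--Teichm\"uller groups, Part 1}, Amer. Math. Soc., 2017.

\bibitem[GLS]{GLS} G.-M.~Greuel, C.~Lossen and E.~Shustin, \emph{Introduction to
singularities and deformations}, Springer, 2007.

\bibitem[GR]{GR} D.~Gaitsgory and N.~Rozenblyum, \emph{A study in derived
algebraic geometry, Vol.~I}, Amer. Math. Soc., 2017.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Hau]{Hau} R.~Haugseng, \emph{The higher Morita category of
$\mathbb E_n$-algebras}, Geom. Topol. 21 (2017).

\bibitem[Hin]{Hin} V.~Hinich, \emph{Tamarkin's proof of Kontsevich formality
theorem}, Forum Math. 15 (2003).

\bibitem[HK]{HK} Z.~Hua and B.~Keller, \emph{Cluster categories and rational
curves}, Geom. Topol. 28 (2024).

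\bibitem[KSW]{KSW} E.~Karlsson, C.~I.~Scheimbauer and T.~Walde, \emph{Assembly of
constructible factorization algebras}, arXiv:2403.19472.

\bibitem[Lur]{Lur} J.~Lurie, \emph{On the classification of topological field
theories}, Current Developments in Mathematics 2008, Int. Press, 2009.

\bibitem[Mat]{Mat} A.~Mathew, \emph{Residue fields for a class of rational
$\mathbf E_\infty$-rings and applications}, J. Pure Appl. Algebra 221 (2017).

\bibitem[MM]{MM} J.~Milnor and J.~Moore, \emph{On the structure of Hopf
algebras}, Ann. of Math. 81 (1965).

\bibitem[Pre]{Pre} A.~Preygel, \emph{Thom--Sebastiani and duality for matrix
factorizations}, arXiv:1101.5834.

\bibitem[Rin]{Rin} G.~Rinehart, \emph{Differential forms on general commutative
algebras}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem[Sal]{Sal} P.~Salvatore, \emph{Configuration spaces with summable
labels}, Progr. Math. 196, Birkh\"auser, 2001.

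\bibitem[Sch]{Sch} J.~Scherk, \emph{\`A propos d'un th\'eor\`eme de Mather et
Yau}, C. R. Acad. Sci. Paris S\'er. I 296 (1983).

\bibitem[\v Sev]{Sev} P.~\v Severa, \emph{Formality of the chain operad of framed
little disks}, Lett. Math. Phys. 93 (2010).

\bibitem[SSS]{SSS} C.~I.~Scheimbauer, P.~Steffens and W.~Stewart, \emph{On
dualizability and invertibility in the higher Morita category},
arXiv:2607.16953.

\bibitem[Tam]{Tam} D.~Tamarkin, \emph{Formality of chain operad of little discs},
Lett. Math. Phys. 66 (2003).

\bibitem[Wal]{Wal} C.~T.~C.~Wall, \emph{Graded Brauer groups}, J. Reine Angew.
Math. 213 (1964).

\bibitem[Wei]{Wei} A.~Weinstein, \emph{The local structure of Poisson manifolds},
J. Differential Geom. 18 (1983).

\end{thebibliography}

\end{document}
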